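\documentclass[12pt]{amsart}
\usepackage{amssymb,esint}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{defi}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Schouten tensor and Ricci pinching]{Ricci bounds from the Schouten tensor and applications to the pinching conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guan, Viaclovsky and Wang showed that a metric whose Schouten tensor lies in the cone $\Gamma_k^+$, $k>n/2$, has positive pinched Ricci curvature. We find the optimal form of their estimate. We then ask whether, on a complete manifold, it improves to a uniform positive lower bound, so that the manifold is compact. We prove this in dimension four, and we exclude Euclidean volume growth in every dimension, with no assumption on the Weyl tensor. In all large dimensions the answer is negative, even for $k=n$: we construct complete noncompact manifolds with positive definite Schouten tensor and $\Ric\ge\frac{1-\eta}{n}Rg>0$. This disproves the Hamilton--Ni pinching conjecture, with an asymptotically optimal pinching constant.
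\end{abstract}
\maketitle

\section{Introduction}

Throughout, $(M^n,g)$ is a connected Riemannian manifold of dimension $n\ge3$, with Ricci tensor $\Ric$ and scalar curvature $R$. Its Schouten tensor is
\[
A_g=\frac1{n-2}\Big(\Ric-\frac{R}{2(n-1)}g\Big),
\]
and $\sigma_k(A_g)$ stands for the $k$th elementary symmetric function of its eigenvalues.

\begin{defi}
The G\aa rding cone is $\Gamma_k^+=\{\lambda\in\R^n:\sigma_1(\lambda)>0,\dots,\sigma_k(\lambda)>0\}$. We write $g\in\Gamma_k^+$ (or $g\in\bar\Gamma_k^+$) when the eigenvalues of $A_g$ lie in this cone (or in its closure).
\end{defi}

The main theorem of Guan, Viaclovsky and Wang \cite{GVW} states that $g\in\bar\Gamma_k^+$, $k\ge2$, implies
\begin{equation}\label{gvw}
\Ric\ge\frac{2k-n}{2n(k-1)}R\,g .
\end{equation}
For $k\ge n/2$ they deduce $\Ric\ge\frac{(2k-n)(n-1)}{k-1}\binom nk^{-1/k}\sigma_k^{1/k}(A_g)\,g$, and they show that $g\in\Gamma_k^+$ implies $\Ric>0$. Lai \cite{Lai} recently found the sharp lower bound for $\det\Ric$ in terms of $\sigma_k(A_g)$, $k>n/2$. Our first result, which is elementary, is the sharp bound for the least eigenvalue.

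\begin{thm}\label{point}
Let $2\le k\le n$, and suppose that $g\in\bar\Gamma_k^+$ and $A_g\ne0$ at a point. Let $\rho$ be the least eigenvalue of $\Ric$ there and put $a=\frac{R-2\rho}{2(n-1)(n-2)}$. Then $a>0$ and
\begin{equation}\label{sharp}
\frac{k\rho}{n-1}\ge(2k-n)a+n\binom nk^{-1}\frac{\sigma_k(A_g)}{a^{k-1}} .
\end{equation}
Equality can occur for every possible pair of values of $R$ and $\sigma_k(A_g)$. If $k>n/2$, then
\begin{equation}\label{sharp2}
\Ric\ge(n-1)\,n^{\frac1k}\Big(\frac{2k-n}{k-1}\Big)^{1-\frac1k}\binom nk^{-\frac1k}\sigma_k^{\frac1k}(A_g)\,g,
\end{equation}
and this constant is optimal.
\end{thm}

\noindent{\it Remark.} Dropping the last term of \eqref{sharp} gives exactly \eqref{gvw}. The constant in \eqref{sharp2} exceeds that of \cite{GVW} by the factor $\big(\frac{n(k-1)}{2k-n}\big)^{1/k}$.
\medskip

Any further improvement has to be global, and the natural question is the following.
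\begin{quote}
If $g\in\Gamma_k^+$ is complete and $k>n/2$, is $\Ric$ bounded below by a positive constant? Equivalently, is $M$ compact?
\end{quote}
By \eqref{gvw}, this is a case of the Hamilton--Ni conjecture (\cite{Ni2}, \cite[Conjecture 1.1]{DJ}): a complete manifold with $\Ric\ge\e Rg\ge0$ for some $\e>0$ should be compact or Ricci-flat. The conjecture holds for $n=3$ by work of Chen--Zhu, Lott, Deruelle--Schulze--Simon and Lee--Topping, see \cite{LT}. It holds for K\"ahler metrics \cite{DJ}, and under the stronger PIC1 pinching condition \cite{DLSST}. For locally conformally flat metrics the question above has a positive answer, see \cite{LW} and its references. The next theorem assumes nothing about the Weyl tensor.

\begin{thm}\label{growth}
Let $(M^n,g)$ be complete, noncompact and not Ricci-flat. Suppose that $g\in\bar\Gamma_2^+$ and $\Ric\ge\e Rg$ for some $\e>0$. Then there is $\delta=\delta(n,\e)>0$ such that for each $o\in M$ and suitable $c_1,c_2>0$,
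\[
c_1r^4\le \operatorname{vol}B(o,r)\le c_2r^{n-\delta}\qquad\text{for all }r\ge1 .
\]
\end{thm}

\begin{cor}\label{four}
Let $g\in\bar\Gamma_k^+$ be complete, with $k>n/2$. If $n\le4$, then $M$ is compact or Ricci-flat. In any dimension, if $M$ has Euclidean volume growth, then it is Ricci-flat.
\end{cor}

Both assertions fail for $k=n/2$, as we note in Section 3. Our main result shows that in high dimensions the volume hypothesis cannot be removed, for any $k$.

\begin{thm}\label{example}
For every $\eta\in(0,1)$ there is $n_0$ with the following property. In each dimension $n\ge n_0$ there is a complete noncompact manifold with $A_g>0$ (that is, $g\in\Gamma_n^+$) and
\[
\Ric\ge\frac{1-\eta}{n}R\,g>0 .
\]
In particular the Hamilton--Ni conjecture is false in all sufficiently large dimensions.
\end{thm}

\begin{cor}\label{threshold}
Let $\e_n$ be the infimum of those $\e>0$ for which every complete $n$-manifold with $\Ric\ge\e Rg\ge0$ is compact or Ricci-flat. Then $\e_n<1/n$ for every $n\ge3$, and $n\e_n\to1$ as $n\to\infty$.
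\end{cor}

We do not estimate $n_0$, and we do not settle the question above for $5\le n<n_0$. Theorem \ref{point} is proved in Section 2, Theorem \ref{growth} in Section 3, and Theorem \ref{example} in Section 4. Notation introduced in a section is local to it.

\section{The optimal curvature restriction}

We use G\aa rding's theorem \cite{Ga} that $\bar\Gamma_k^+$ is convex and $\sigma_k^{1/k}$ is concave on it. Note also that $|\lambda|\le\sigma_1(\lambda)$ on $\bar\Gamma_2^+$.

\begin{proof}[Proof of Theorem \ref{point}]
Let $b$ be the least eigenvalue of $A_g$ and $a'$ the mean of the others. Then $a'\ge\sigma_1(A_g)/n>0$. From $\Ric=(n-2)A_g+\sigma_1(A_g)g$ we get $\rho=(n-1)(a'+b)$ and $a'=a$. Averaging over the permutations of the $n-1$ largest eigenvalues gives
\[
\sigma_k(A_g)\le\sigma_k(b,a,\dots,a)=\binom nk\frac{a^{k-1}}n\big((n-k)a+kb\big),
\]
which is \eqref{sharp}. Equality holds for the vectors $(b,a,\dots,a)$ with $-\frac{n-k}ka\le b\le a$. These lie in $\bar\Gamma_k^+$, and on them $\sigma_k/\sigma_1^k$ takes every value between $0$ and its maximum.

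If $k>n/2$, split $(2k-n)a$ into $k-1$ equal parts and apply the arithmetic--geometric mean inequality in \eqref{sharp}. This gives \eqref{sharp2}, with equality when $b=\frac{k+1-n}{k-1}a$.
\end{proof}

\section{Volume growth of complete metrics}

We begin with the facts about nonnegative Ricci curvature that we need. Let $H_t$ be the heat kernel and $P_t$ the heat semigroup. For $o\in M$ write $V(r)=\operatorname{vol}B(o,r)$, $d=d(o,\cdot)$ and
\[
H=H_t(o,\cdot)=(4\pi t)^{-n/2}e^{-f},\qquad D=\n^2f-\frac g{2t},
\]
\[
\mathcal E(t)=t\Big(\int_M\big(|D|^2+\Ric(\n f,\n f)\big)H\Big)^{1/2}.
\]

\begin{pro}\label{standard}
On a complete noncompact manifold with $\Ric\ge0$ the following hold, with $C=C(n)$.

(i) The volume is doubling, and a Lipschitz function $\varphi$ supported in a ball of radius $r$ satisfies $(\fint|\varphi|^{\frac n{n-1}})^{\frac{n-1}n}\le Cr\fint|\n\varphi|$ on that ball.

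(ii) We have $C^{-1}e^{-d^2/3t}\le V(\sqrt t)H\le Ce^{-d^2/5t}$ and
\[
\Delta f\le\frac n{2t},\qquad t|\n f|^2\le C\Big(1+\frac{d^2}t\Big),\qquad H_t+\sqrt t\,|\n H_t|+t|\p_tH_t|\le CH_{2t}.
\]

(iii) For $r\ge1$,\quad $\displaystyle2\int_1^{r^2}\mathcal E^2\,\frac{dt}t=\log\frac{r^n}{V(r)}+O(1)$.
\end{pro}

For (i) and (ii) see \cite{SC,LY,Ko}. Part (iii) is Ni's entropy formula \cite{Ni1}. The function $W=\int(t|\n f|^2+f-n)H$ satisfies $W'=-2\mathcal E^2/t$, and $W=\log(t^{-n/2}V(\sqrt t))+O(1)$ by (ii). No curvature upper bound is needed, since (ii) allows one to integrate Ni's pointwise identity against cutoff functions whose Laplacians tend uniformly to zero.

Now let $(M,g)$ be as in Theorem \ref{growth}, with $\e\le1$. Put $A=A_g$, $J=\sigma_1(A)$ and $T=Jg-A$. Then $J\not\equiv0$ and
\begin{equation}\label{basic}
|A|\le J,\qquad\Ric=(n-2)A+Jg\ge\e Jg,\qquad\dv T=0,
\end{equation}
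the last being the contracted Bianchi identity. Constants $C$ depend only on $n$ and $\e$.

We shall twice use a standard absorption argument. Fix $K\ge1$ and a ball $B(x,r)$. Let $\Phi(y,s)\ge0$ be bounded on the set of $(y,s)$ with $d(x,y)+2Ks\le2Kr$. Suppose that on this set, for every $\kappa>0$,
\[
\Phi(y,s)\le\kappa\,\Phi(y,Ks)+C_\kappa L,\qquad\Phi(y,Ks)\le C\sup_{y'\in B(y,Ks)}\Phi(y',s/2).
\]
The pairs $(y',s/2)$ belong to the same set. Taking the supremum with $\kappa$ small therefore gives $\Phi(x,r)\le CL$. In both applications the second hypothesis follows from volume doubling.

The first lemma localizes the almost-Schur argument of De Lellis and Topping \cite{DT}; a different localization is used for K\"ahler metrics in \cite{DJ}. The use of the $3$-Laplacian is borrowed from the theory of Hessian measures \cite{TW}.

\begin{lem}\label{rh}
Let $\Delta u=J$ near the closure of $B(x,8r)$. Put $E=A-\n^2u$ and $e=2\sigma_2(A)+|E|^2+\Ric(\n u,\n u)$. Then
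\[
\fint_{B(x,r)}\big(r^2e+|\n u|^2\big)\le C\Big(\fint_{B(x,8r)}|\n u|\Big)^2 .
\]
\end{lem}

\begin{proof}
We have $\tr E=0$ and $\dv E=-\Ric(\n u)$. Hence
\[
\dv(T\n u)=2\sigma_2(A)+\langle A,E\rangle,\quad
\dv(E\n u)=\langle A,E\rangle-|E|^2-\Ric(\n u,\n u),
\]
so that $e=\dv((T-E)\n u)$. By \eqref{basic} we have $Jg+A\ge\e Jg$, and thus
\[
\dv(|\n u|\n u)\ge(\e J-|E|)|\n u| .
\]
Take a ball $B(y,2s)\subset B(x,8r)$ and scale so that $s=1$. Let $\chi$ be a cutoff function on this ball which equals $1$ on $B(y,1)$. The two divergence formulas give
\[
\int\chi^4e\le C\int\chi^3(J+|E|)|\n u|,\qquad
\e\int\chi^3J|\n u|\le\int\chi^3|E||\n u|+C\int\chi^2|\n u|^2 .
\]
Since $e\ge|E|^2$, Young's inequality yields
\begin{equation}\label{cacc}
\int\chi^4e+\int\chi^3(J+|E|)|\n u|\le C\int\chi^2|\n u|^2 .
\end{equation}
As $|\n^2u|\le J+|E|$, this bounds the gradient of $\chi^3|\n u|^2$ in $L^1$. By Proposition \ref{standard}(i),
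\[
\Big(\fint_{B(y,s)}|\n u|^{\frac{2n}{n-1}}\Big)^{\frac{n-1}n}\le C\fint_{B(y,2s)}|\n u|^2 .
\]
Interpolate $L^2$ between $L^1$ and $L^{2n/(n-1)}$. The absorption argument then applies on $B(x,2r)$, with $K=2$, $L=\int_{B(x,8r)}|\n u|$ and $\Phi(y,s)=\operatorname{vol}B(y,s)\,(\fint_{B(y,s)}|\n u|^2)^{1/2}$. It bounds $\fint_{B(x,2r)}|\n u|^2$ as required, and \eqref{cacc} bounds the mean of $e$.
\end{proof}

\begin{lem}\label{average}
$\Psi(x,r):=r^2\fint_{B(x,r)}J\le C$ for all $x$ and $r$.
\end{lem}

\begin{proof}
Scale so that $r=1$, normalize the measure so that $B(x,1)$ has mass one, and put $\Psi=\Psi(x,17)$. We may assume $\Psi>0$. Solve $\Delta u=J$ with zero boundary values on a smooth domain $\Omega$ with $B(x,16)\Subset\Omega\Subset B(x,17)$. Testing with truncations of $u$ gives $\int_{\{|u|\le s\}}|\n u|^2\le Cs\Psi$. By the Sobolev inequality, $\{|u|\ge s\}$ has measure at most $C(\Psi/s)^{n/(n-2)}$. Summing over the levels $s=2^j\Psi$ gives $\int_\Omega|\n u|\le C\Psi$. By Lemma \ref{rh},
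\[
\int_{B(x,2)}J|\n u|^2\le C\Psi^2,\qquad\int_{B(x,2)}|\n^2u|\le C\Psi .
\]
For $0<\kappa<1$ and $\lambda>0$ let $\zeta=(1+|\n u|^2/\lambda^2)^{-\kappa/2}$. Then
\[
\dv(\zeta\n u)\ge\zeta J-\kappa|\n^2u|,\qquad\zeta|\n u|\le\lambda^\kappa|\n u|^{1-\kappa},\qquad1-\zeta\le|\n u|^2/\lambda^2 .
\]
Integrating against a cutoff function, we find
\[
\Psi(x,1)\le C\big(\kappa\Psi+\lambda^\kappa\Psi^{1-\kappa}+\Psi^2/\lambda^2\big).
\]
With $\lambda=\Psi^{3/4}$ the right side is at most $C\kappa\Psi+C_\kappa$. The absorption argument with $K=17$ and $L=1$ finishes the proof.
\end{proof}

By Lemma \ref{average} and the Gaussian upper bound, $P_tJ\le C/t$ on $M$. Put $\gamma=\e/8$ and
\[
a(t)=P_tJ(o),\qquad m(t)=t\,a(t),\qquad\mu(t)=\sup_{s\ge t}(t/s)^\gamma m(s).
\]
Thus $0<m\le\mu\le C$.

We now solve $\Delta u=J$ globally; compare \cite{NST}. The functions $u_\tau=-\int_0^\tau P_sJ\,ds$ satisfy $\Delta u_\tau=J-P_\tau J$, and by Proposition \ref{standard}(ii),
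\[
|\n u_\tau|\le C\int_0^\infty s^{-1/2}P_sJ\,ds .
\]
The right side is locally bounded. So a subsequence of $u_\tau-u_\tau(o)$ converges, as $\tau\to\infty$, to a smooth solution $u$ of $\Delta u=J$ with the same gradient bound. The Gaussian lower bound and the semigroup property give $\fint_{B(o,r)}P_sJ\le Ca(s+r^2)$. Hence, for $r\ge\sqrt t$,
\[
\fint_{B(o,r)}|\n u|\le Ct^{-\gamma}\mu(t)\int_0^\infty s^{-1/2}(s+r^2)^{\gamma-1}ds\le\frac{C\mu(t)}{\sqrt t}.
\]
Lemma \ref{rh} now gives
\begin{equation}\label{balls}
\fint_{B(o,r)}\Big(e+\frac{|\n u|^2}t\Big)\le\frac{C\mu(t)^2}{t^2}\qquad(r\ge\sqrt t).
\end{equation}
Summing over dyadic annuli and using Proposition \ref{standard}(ii), we obtain
\begin{equation}\label{heatenergy}
\int_M\big(e+|\n f|^2|\n u|^2\big)H\le C\mu(t)^2/t^2 .
\end{equation}

\begin{lem}\label{ode}
For almost every $t\ge1$ we have $tm'\ge2\gamma m-C\mathcal E\mu$.
\end{lem}

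\begin{proof}
Let $\mathcal E(t)<\infty$ and put $\hat D=(\tr D)g-D$. Then $\dv\hat D=-\Ric(\n f)$ and
\[
\langle T,D\rangle-\langle\hat D,\n^2u\rangle=\langle\hat D,E\rangle=-\langle D,E\rangle .
\]
So the vector field $X=H(T\n f-\hat D\n u)$ satisfies
\[
\frac{\dv X}H=\frac{(n-1)J}{2t}-T(\n f,\n f)-\langle D,E\rangle+\Ric(\n f,\n u)+\hat D(\n f,\n u).
\]
By \eqref{heatenergy} and the Cauchy--Schwarz inequality, the last three terms have norm at most $C\mathcal E\mu/t^2$ in $L^1(H\,d\mathrm{vol})$. Both $X$ and $\dv X$ are integrable, so $\int\dv X=0$. By \eqref{basic} we have $T\le\frac{n-1-\e}{n-2}Jg$, and $\Delta f\le n/2t$ gives
\[
\int J|\n f|^2H=a'+\int JH\Delta f\le a'+\frac n{2t}a .
\]
Therefore
\[
\frac{n-1}{2t}\,a\le\frac{n-1-\e}{n-2}\Big(a'+\frac n{2t}a\Big)+\frac{C\mathcal E\mu}{t^2}.
\]
This is $tm'\ge\frac{(n-2)\e}{2(n-1-\e)}m-C\mathcal E\mu$, and the coefficient of $m$ is at least $2\gamma$.
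\end{proof}

\begin{lem}\label{entropy}
Let $K>0$. If $tm'\ge(2\gamma-K\mathcal E)m$ almost everywhere on $\{t\ge1:m=\mu\}$, then $V(r)=O(r^{n-16\gamma^2/K^2})$ as $r\to\infty$.
\end{lem}

\begin{proof}
Let $z=t^{-\gamma}m$ and $Z(t)=\sup_{s\ge t}z(s)=t^{-\gamma}\mu(t)$. The function $Z$ is locally Lipschitz. It is locally constant where $z<Z$, and $Z'=z'$ almost everywhere on $\{z=Z\}$. Hence
\[
t(\log Z)'\ge\min(0,\gamma-K\mathcal E)\ge-\frac{K^2\mathcal E^2}{4\gamma}.
\]
Integrate from $1$ to $r^2$, and use $Z(r^2)\le Cr^{-2\gamma}$ and Proposition \ref{standard}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth} and Corollary \ref{four}]
Lemmas \ref{ode} and \ref{entropy} give the upper bound. By \eqref{balls} with $t=r^2$,
\[
\e\int_{B(o,r)}J|\n u|^2\le CV(r)/r^4 .
\]
Since $\Delta u=J$, the gradient of $u$ does not vanish identically on the nonempty open set $\{J>0\}$. This gives the lower bound. The corollary follows, because \eqref{gvw} supplies the pinching when $k>n/2$.
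\end{proof}

\noindent{\it Remark.} Let $n$ be even, $w=\log(1+|x|^2)$ and $g_s=e^{-2sw}|dx|^2$ on $\R^n$. Then
\[
A_{g_s}=sA_{g_1}+s(1-s)\big(\tfrac12|dw|^2|dx|^2-dw\otimes dw\big).
\]
Here $A_{g_1}>0$ and $(-1,1,\dots,1)\in\bar\Gamma^+_{n/2}$. So for $0<s<1/2$ the metric $g_s$ lies in $\Gamma_{n/2}^+$, is complete, and has Euclidean volume growth.

\begin{pro}\label{einstein}
$\e_n<1/n$ for every $n\ge3$.
\end{pro}

\begin{proof}
Let $M$ be complete, noncompact and not Ricci-flat, with $\Ric\ge\e'Rg\ge0$. If $\e'$ is close to $1/n$, the trace-free part of $A$ satisfies $|A^\circ|\le\kappa J$ with $\kappa$ as small as we wish. Then $2\sigma_2(A)\ge J^2/2$. Apply the above with $\e=1/2n$, so that all constants depend only on $n$. By \eqref{heatenergy}, $\int J^2H\le C\mu^2/t^2$. Integrating
\[
\dv(T\n H)=\tfrac{n-1}nJ\Delta H-H\langle A^\circ,df\otimes df-D\rangle
\]
gives $t^2|a'|\le C\kappa(1+\mathcal E)\mu$, and so $tm'\ge m-C\kappa(1+\mathcal E)\mu$. For small $\kappa$, Lemma \ref{entropy} applies with $K=C\kappa$ and gives $V(r)\to0$, which is absurd.
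\end{proof}

\section{Noncompact manifolds with positive Schouten tensor}

The examples are small perturbations of a Ricci-flat product $M=N^m\times\R^q$, where $N$ is a Gibbons--Hawking four-manifold of infinite topological type. To be the linearized Ricci tensor of a perturbation, a tensor $S$ must satisfy $\dv S=\frac12d\tr S$. For
\begin{equation}\label{S}
S=B+\frac{2\phi-\tr B}{n-2}\,g
\end{equation}
this identity reads $\dv B=d\phi$. We therefore look for a rapidly decaying $\phi>0$ and an almost nonnegative $B$ whose trace is small compared with $\phi$. The manifold $N$ is chosen so that $\dv b=dF$ has solutions which are small on average, and the many factors are used to turn this into a pointwise bound. The Euclidean factor plays the role of time, much as in \cite[\S6]{Pe}.

We first fix a small $\eta$, then a small $\ell$ with $1/\ell$ an integer, and then a large $m$. The constants $C$, $c$ and those implicit in $\asymp$ are absolute. The constants $C_\ell$ may depend on $\eta$ and $\ell$, but not on $m$. All of them may depend on the number of derivatives taken. Euclidean derivatives are written $\p$.

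\medskip\noindent{\it The manifold $N$.} Let $s_j=2^j\ell^{-20}$ for $j\ge0$. Divide $[-s_0,s_0]^3$ into cubes $Q$ of side $\ell s_0$, and put $s_Q=s_0$ for these. Divide each shell $[-s_{j+1},s_{j+1}]^3\setminus(-s_j,s_j)^3$ into cubes $Q$ of side $\ell s_j$, and put $s_Q=s_j$. Let $c_Q$ be the centre of $Q$ and $Q^*$ the open concentric cube $1.1\,Q$. Put
\[
a_Q=\ell^3s_Q,\qquad\nu_Q=\lceil s_Q^{1/2}\rceil,\qquad V_Q=\ell^{-3}s_Q^{-1/2}\asymp\nu_Q/a_Q .
\]
The three points $p=c_Q+\frac14\ell s_Qe_i$ are the \emph{sites} of $Q$. The balls of radius $\ell s_Q/8$ about them are disjoint and meet no other enlarged cube. At each site we place a cluster of $\nu_Q$ \emph{poles} $p+js_Q^{1/4}e_1$, $0\le j<\nu_Q$. They lie within distance $\ell^2a_Q$ of $p$. Define
\[
V(x)=\sum_{\text{poles }p'}\frac1{2|x-p'|},\qquad g_N=V|dx|^2+V^{-1}\alpha^2,\qquad d\alpha=*dV .
\]
Here $\alpha$ is a connection on a circle bundle over the complement of the poles. The $j$th shell contains $\asymp\ell^{-3}s_j^{1/2}$ poles, so the sum converges. Adding one point over each pole gives a smooth hyperk\"ahler, hence Ricci-flat, four-manifold $N$ \cite{AKL}. Functions on $\R^3$ are regarded as functions on $N$, and on them $\Delta=V^{-1}\sum\p_i^2$.

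On $Q^*$ let $d=|x-p|$, where $p$ is the nearest site of $Q$. Let $V'$ be $V$ minus the contribution of the cluster at $p$. Summing over the other clusters, shell by shell, gives $V'\asymp V_Q$ and $|\p^jV'|\le CV_Q(\ell s_Q)^{-j}$. Consequently
\begin{gather}
V\ge cV_Q\ \text{ on }Q^*,\qquad V\asymp V_Q,\quad|\p^jV|\le CV_Qd^{-j}\ \text{ for }d\ge a_Q/2,\label{V1}\\
\p V=-\frac{\nu_Q(x-p)}{2|x-p|^3}+O\Big(\frac{\ell^2\nu_Q}{a_Q^2}\Big)\quad\text{for }2a_Q\le d\le3a_Q .\label{V2}
\end{gather}
The first inequality shows that $N$ is complete.

Moreover $N$ has bounded geometry. Indeed, the poles are far apart, and if $d_0$ is the distance to the nearest one, then $V=\frac1{2d_0}+V_0$ with $0\le V_0\le C$. On $\{d_0<2\}$ the function $V_0$ is harmonic, so the usual coordinates on $\R^4$ around the poles are uniformly controlled. Where $d_0\ge1/2$ we have $|\p^jV|\le CVd_0^{-j}$, while $V^{1/2}d_0$ and the length of the fibre are bounded below.

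Choose a partition of unity $\psi_Q$ with support in $1.05\,Q$ and $|\p^j\psi_Q|\le C(\ell s_Q)^{-j}$. Put
\[
r_Q=\ell^{-3/2}(s_0+|c_Q|)^{3/4}\asymp V_Q^{1/2}s_Q,\qquad r=\sum_Q\psi_Qr_Q .
\]
Neighbouring values of $r_Q$ differ by at most $C\ell r_Q$, so $|\p^jr|\le C\ell r(\ell s_Q)^{-j}$ for $j\ge1$. Thus $r$ is constant on each ball $\{d\le\ell s_Q/8\}$, and on $N$
\begin{equation}\label{r}
|\n r|\le C,\qquad|\Delta r|\le C/(\ell r).
\end{equation}

Let $t\ge1$ be a parameter, $\lambda=\ell^{1/4}$ and $\Lambda=\ell^{-3/2}$. Define
\begin{gather*}
f=-2\log(r^8+\lambda^4t^4),\qquad f_1=-2\log(r^8+\Lambda^4t^4),\qquad F=f-f_1,\\
\theta(r,t)=\frac{r^8}{r^8+\lambda^4t^4}\cdot\frac{\Lambda^4t^4}{r^8+\Lambda^4t^4}.
\end{gather*}
Then $r\p_rF=-16(1-\lambda^4/\Lambda^4)\theta$, $|r\p_r\theta|\le8\theta$ and $|t\p_t\theta|\le4\theta$. Also $\theta r^2\le\Lambda t$ and $\theta r^{-2}\le1/(\lambda t)$. From \eqref{r} we get
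\begin{equation}\label{F}
t|\n F|^2\le C\ell^{-1/4},\quad t|\Delta F|\le C\ell^{-5/4},\quad t|\n f_1|^2+t|\Delta f_1|\le C\ell^{1/2}.
\end{equation}

The next lemma is known (compare \cite{IO}); we recall the short proof. Call a compactly supported vector field $\mathcal F$ on $\R^3$ \emph{balanced} if $\int\mathcal F=\int x\times\mathcal F=0$. The divergence of a compactly supported symmetric tensor is balanced.

\begin{lem}\label{symdiv}
Let $U\subset\R^3$ be an open cube or spherical shell and let $K\subset U$ be compact. There is a linear map taking each smooth balanced $\mathcal F$ supported in $K$ to a symmetric tensor $\Pi\in C_c^\infty(U)$ with $\p_j\Pi_{ij}=\mathcal F_i$ and
\[
|\Pi(x)|\le C\int\frac{|\mathcal F(x')|}{|x-x'|^2}\,dx',\qquad\|\Pi\|_{C^j}\le C\|\mathcal F\|_{C^j}.
\]
The constants depend on $(U,K)$, and the first is invariant under similarities.
\end{lem}

\begin{proof}
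The tensor $\Pi_0(x)=\frac3{4\pi}\int|z|^{-5}\,(z\cdot\mathcal F(x-z))\,z\otimes z\,dz$ has divergence $\mathcal F$ and satisfies both estimates. Multiply it by a fixed function in $C_c^\infty(U)$ equal to $1$ near $K$. It remains to treat a balanced error $\mathcal F'$, all of whose derivatives are bounded by $C\|\mathcal F\|_{L^1}$.

Bogovskii's operator \cite[\S III.3]{Gal} inverts the divergence on functions in $C_c^\infty(U)$ of mean zero, with compact support and bounds in all Sobolev norms. Use it to solve $\p_jW_{ij}=\mathcal F'_i$. Since $\mathcal F'$ is balanced, $W_{ij}-W_{ji}$ has mean zero. So we can also solve $\p_lG_{ijl}=\frac12(W_{ij}-W_{ji})$ with $G_{ijl}=-G_{jil}$. The symmetric tensor $\frac12(W_{ij}+W_{ji})+\p_l(G_{ilj}+G_{jli})$ has divergence $\mathcal F'$.
\end{proof}

The clusters enter through the following lemma: they can absorb an arbitrary force.

\begin{lem}\label{anchor}
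There is a symmetric tensor $b=\sum_Qb_Q$ on $N$, smooth in $(x,t)$, with $\dv b=dF$. Each $b_Q$ is supported over $Q^*\cap\{d>a_Q\}$, and
\[
|b_Q|\le C\theta\,\ell^3s_Q^2\,d^{-2},\qquad|\n^j(t\p_t)^ib_Q|\le C_\ell\,\theta\,r^{-j}.
\]
\end{lem}

\begin{proof}
Fix $Q$ and write $s,a,\nu$ for $s_Q,a_Q,\nu_Q$. For a symmetric tensor $\Pi$ and a function $\mu$ on $\R^3$, supported away from the poles, put
\[
b_Q=\Pi_{ij}\,dx^idx^j+\Big(\frac{\Pi_{ii}}V-2\mu\Big)V^{-1}\alpha^2 .
\]
Let $X$ be a circle-invariant vector field on $N$ which projects to $\xi$. Modulo terms mixing $\alpha$ and $dx$,
\[
\mathcal L_Xg_N=V\mathcal L_\xi|dx|^2+(\xi V)\big(|dx|^2-V^{-2}\alpha^2\big).
\]
Hence $V\langle b_Q,\n X\rangle=\Pi_{ij}\p_i\xi_j+\mu\,\xi V$. The volume form of $N$ is $V\,dx\wedge\alpha$, so integration by parts gives
\[
V\dv b_Q=(\p_j\Pi_{ij}-\mu\,\p_iV)\,dx^i .
\]
Thus $\dv b_Q=\psi_Q\,dF$ provided that $\Pi$ has Euclidean divergence
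\[
\mathcal F=\psi_QV\p F+\mu\,\p V .
\]

Put $I=\theta(r_Q,t)V_Q\ell^3s^2$, so that $|\psi_QV\p F|\le CI(\ell s)^{-3}$. Fix a nonzero bump function $\varsigma\ge0$ supported in $[2,3]$, and take
\[
\mu=\frac1{\nu a^2}\sum_p\varsigma\Big(\frac{|x-p|}a\Big)\,z_p\cdot(x-p),
\]
where $p$ runs over the sites of $Q$ and $z_p\in\R^3$. By \eqref{V2}, up to errors $O(\ell^2\max|z_p|)$,
\[
\int\mu\,\p V=-c\sum_pz_p,\qquad\int\frac{x-c_Q}{\ell s}\times\mu\,\p V=-c\sum_p\frac{p-c_Q}{\ell s}\times z_p
\]
with $c>0$. The right sides define a fixed linear map $\R^9\to\R^6$. It is onto because the sites are not collinear. For small $\ell$ we can therefore choose the $z_p$, linearly in $F$ and with $|z_p|\le CI$, so that $\mathcal F$ is balanced. Then $|\mu|\le CI/(V_Qa^2)$ and $|\mu\,\p V|\le CIa^{-3}$.

Lemma \ref{symdiv} on $Q^*$ gives $\Pi'$ with divergence $\mathcal F$ and $|\Pi'|\le CI(d+a)^{-2}$. We still have to remove $\Pi'$ from the clusters. At each site let $\kappa$ be a cutoff function equal to $1$ on $\{d\le2a\}$ and $0$ on $\{d\ge3a\}$. Since $\mathcal F=0$ on $\{d\le2a\}$, the divergence of $\kappa\Pi'$ is supported in $\{2a\le d\le3a\}$. It is balanced and bounded by $CIa^{-3}$. By Lemma \ref{symdiv} it is also the divergence of a tensor supported in $\{a<d<4a\}$ and bounded by $CIa^{-2}$. Replacing $\kappa\Pi'$ by this tensor, we obtain $\Pi$.

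The first estimate follows from $|b_Q|\le C(|\Pi|/V+|\mu|)$. All the steps are linear in $F$ and independent of $t$. So the components of $(t\p_t)^ib_Q$ in the orthonormal coframe $V^{1/2}dx^l$, $V^{-1/2}\alpha$ have $j$th Euclidean derivatives bounded by $C_\ell\theta s^{-j}$. With \eqref{V1} and $r\asymp V_Q^{1/2}s$, this gives the second estimate.
\end{proof}

The next lemma says that $|b|$ is dominated by the Laplacian of a small function.

\begin{lem}\label{potentials}
There are smooth functions $v$ and $u$ on $N\times[1,\infty)$ with the following properties.

(i) The function $\omega=\Delta v+\ell^{1/2}$ satisfies $|b|\le\omega$ and $|t\p_t\omega|\le4\omega$, and
\[
|v|\le C\ell^{3/2}\log(1/\ell)\,t,\qquad|\n v|^2\le C\ell^{3/2}t\,\omega,\qquad|\n^j(t\p_t)^iv|\le C_\ell\theta r^{2-j}.
\]

(ii) $\Delta u=2\p_tf$ and $|u|+t|\n u|^2\le C\ell^{1/4}$. The last bound also holds for $t\p_tu$, and $|\n^2u|\le C_\ell t^{-1/2}$.
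\end{lem}

\begin{proof}
(i) Near a site of $Q$, in the notation of the last proof, take a standard cutoff $\gamma(d)$ which rises from $0$ to $1$ on $[a/2,a]$, equals $1$ on $[a,\ell s/16]$, and falls to $0$ on $[\ell s/16,\ell s/8]$. Put
\[
v=-K\theta(r_Q,t)\,\ell^3r_Q^2\int_d^\infty\frac{\gamma(\sigma)}\sigma\,d\sigma
\]
there, and $v=0$ outside these balls. On $\{d\le\ell s/16\}$ we have, by \eqref{V1},
\[
\Delta v\ge cK\theta\ell^3s^2\gamma\,d^{-2},\qquad|\n v|^2\le CK\theta\ell^3r^2\Delta v .
\]
So $\Delta v\ge|b|$ on this set if $K$ is a large absolute constant. Elsewhere $|b|+|\Delta v|\le C\ell$ and $|\n v|^2\le C\theta\ell^4r^2$. In particular $|\Delta v|\le\omega$ everywhere. The claims now follow from $\theta r^2\le\Lambda t$ and $|t\p_t\theta|\le4\theta$.

(ii) If the set $\{r\le\sigma\}$ is not empty, it lies in a ball $\{|x'|\le s\}$ with $s\ge s_0$ and $\ell^{-3}s^{3/2}\le C\sigma^2$. Hence, for every $x$,
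\[
\int_{\{r\le\sigma\}}\frac{V(x')}{|x-x'|}\,dx'\le C\sum_{\text{poles }p'}\frac{s^2}{s+|p'|}\le C\ell^{-3}s^{3/2}\le C\sigma^2 .
\]
Let $u$ be the Newtonian potential of $2V\p_tf$. Since $|t\p_tf|\le8\min(1,(\lambda t/r^2)^4)$, summation over dyadic $\sigma$ gives $|u|\le C\lambda$. The equation $\Delta u=2\p_tf$ holds away from the poles, and then on all of $N$ because $u$ is bounded. Apply $|\n P_\tau\varphi|\le C\tau^{-1/2}\sup|\varphi|$ to
\[
u=P_{\lambda t}u-\int_0^{\lambda t}P_\tau\Delta u\,d\tau
\]
to get $t|\n u|^2\le C\lambda$. The derivatives $(t\p_t)^iu$ are treated in the same way. The Hessian bound follows from Schauder estimates on unit balls.
\end{proof}

Call a $t$-dependent tensor $\tau$ on $N$ \emph{tame} if $|\n^j(t\p_t)^i\tau|\le C_\ell t^{-j/2}$ for $i,j\le4$. We have $\theta r^{-j}\le C_\ell t^{-j/2}$ for $|j|\le8$. Also $|\n^jr|\le C_\ell r^{1-j}$, by \eqref{V1} and because $r$ is constant near the clusters. It follows that
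\begin{equation}\label{tame}
b,\quad\omega,\quad v/t,\quad t^{-1/2}dv,\quad t^{1/2}dF,\quad t\Delta F,\quad t^{1/2}df,\quad t\p_tf\qquad\text{are tame.}
\end{equation}

\medskip\noindent{\it The product.} Let $m\le q\le2m$ and $n=4m+q$. Give $M=N^m\times\R^q$ the product metric $g$. Write its points as $(x_1,\dots,x_m,y)$, and from now on set $t=1+|y|^2/q$.

\begin{pro}\label{linear}
If $\ell$ is small in terms of $\eta$, and $m$ is large in terms of $\eta$ and $\ell$, there are a smooth function $\phi>0$ and a smooth symmetric tensor $B$ on $M$ with
\[
\dv B=d\phi,\qquad B\ge-\frac{C\eta}n\,\phi\,g,\qquad\tr B\le C\eta\,\phi .
\]
The ratio of $\phi$ to $\prod_i(r(x_i)^2+t)^{-8/m}$ is bounded above and below, and $(|\n\phi|+|B|+|\n B|)/\phi$ is bounded.
\end{pro}

\begin{proof}
In Steps 1 and 2 we work on $N^m$, with $t$ as a parameter. For a function or covariant tensor $\tau$ on $N$ put $\bar\tau=\frac1m\sum_i\pi_i^*\tau$, where the $\pi_i$ are the projections. Averaging commutes with $d$, $\dv$ and $\Delta$. Contracting two averages gains a factor $1/m$:
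\begin{equation}\label{contract}
\langle d\bar\varphi,d\bar\psi\rangle=\tfrac1m\ov{\langle d\varphi,d\psi\rangle},\qquad\bar\tau(\n\bar\varphi)=\tfrac1m\ov{\tau(\n\varphi)} .
\end{equation}
For a two-tensor, the operator norm of $\bar\tau$ is at most $\frac1m\sup|\tau|$.

\smallskip\noindent{\it Step 1: an approximate solution.} Let $0\le\chi\le1$ be smooth, equal to $1$ on $(-\infty,\eta]$ and to $0$ on $[2\eta,\infty)$. Put
\[
w=\bar\omega,\qquad\Theta(w)=\frac{1-\chi(w)}{w-\ell^{1/2}},\qquad\phi=\exp\Big(\bar f+\int_0^w\chi\Big).
\]
Since $\Delta\bar v=w-\ell^{1/2}$, we have $\Theta\,\Delta\bar v=1-\chi$. Also $0\le\Theta\le2/\max(w,\eta)$. Define $B_0=B_1+B_2$, where
\begin{align*}
B_1&=\phi\,\chi(w)\,\ov{b+\omega g_N},\\
B_2&=\phi\,\Theta(w)\big(d\bar F\otimes d\bar v+d\bar v\otimes d\bar F-\Delta\bar F\;\ov{vg_N}\big)-\phi\,\ov{ug_N}.
\end{align*}
By Lemma \ref{potentials}, $B_1\ge0$ and $\tr B_1\le8\phi\chi(w)w\le16\eta\phi$. By \eqref{F} and Lemma \ref{potentials}, the operator norm of $B_2$ is at most
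\[
\frac{C\phi}m\Big(\eta^{-1/2}\ell^{5/8}+\eta^{-1}\ell^{1/4}\log(1/\ell)+\ell^{1/4}\Big)\le\frac{\eta\phi}m
\]
if $\ell$ is small. Hence
\begin{equation}\label{B0}
B_0\ge-\frac{\eta\phi}m\,g,\qquad\tr B_0\le20\eta\phi .
\end{equation}

\smallskip\noindent{\it Step 2: the error.} For a function $z$ on $N^m$ we have $\dv(z\bar\tau)=z\,\ov{\dv\tau}+\bar\tau(\n z)$ and
\begin{multline*}
\dv\big(z(d\bar F\otimes d\bar v+d\bar v\otimes d\bar F)\big)=z(\Delta\bar F\,d\bar v+\Delta\bar v\,d\bar F)\\
+\langle dz,d\bar F\rangle d\bar v+\langle dz,d\bar v\rangle d\bar F+z\,d\langle d\bar F,d\bar v\rangle .
\end{multline*}
Let $\mathcal R$ collect the terms of $\dv B_0$ of the form $\bar\tau(\n z)$, together with those from the last line. Since $\dv b=dF$,
\[
\dv B_0=\phi\big(\chi\,d\bar F+\chi\,dw+(1-\chi)d\bar F-d\bar u\big)+\mathcal R .
\]
As $d\phi=\phi(d\bar f+\chi\,dw)$, the error is
\[
E:=d\phi-\dv B_0=\phi\,d(\bar f_1+\bar u)-\mathcal R .
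\]
Each coefficient $z$ is a function of $\bar f$, $w$ and $\Delta\bar F$. By the chain rule, \eqref{contract}, \eqref{tame} and Lemma \ref{potentials}(ii), $\mathcal R$ is a sum of a fixed number of terms $\frac1m\phi\,z'\,\bar\zeta$ of the following kind. The one-form $\zeta$ on $N$ satisfies $t^{1/2}|\zeta|+t|\dv\zeta|\le C_\ell$. The factor $z'$ is a smooth function, independent of $m$, of a fixed number of averages $\bar\varphi$ with $|\varphi|+t^{1/2}|\n\varphi|\le C_\ell$. Therefore
\[
|\mathcal R|\le C_\ell\,\phi\,m^{-3/2}t^{-1/2},\qquad|\dv\mathcal R|\le C_\ell\,\phi/(mt).
\]
Now $\Delta u=2\p_tf$ and $\p_t\phi=\phi(\p_t\bar f+\chi\,\p_tw)$. Using \eqref{contract} once more,
\[
|\dv E-2\p_t\phi|\le\phi\Big(|\Delta\bar f_1|+2\chi(w)|\p_tw|+\frac{C_\ell}{mt}\Big).
\]
Here $\chi(w)|t\p_tw|\le4\chi(w)w\le8\eta$. Taking $\ell$ small and then $m$ large, we get from \eqref{F}, \eqref{tame} and Lemma \ref{potentials}
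\begin{equation}\label{E}
|E|\le\frac{\eta\phi}{\sqrt{mt}},\qquad|\dv E-2\p_t\phi|\le\frac{17\eta\phi}t,\qquad|t\p_t\phi|+|t^2\p_t^2\phi|\le C_\ell\phi .
\end{equation}

\smallskip\noindent{\it Step 3: removing the error.} We now work on $M$, and a subscript $x$ refers to $N^m$. Let $Y=\frac12dt=\frac1q\sum y_j\,dy_j$, so that $|Y|^2\le t/m$. Define
\[
\xi(x,y)=q\int_0^1\sigma^{q-1}E(x,\sigma y)\,d\sigma,\qquad
\beta(x,y)=q\int_0^1\sigma^q(2\p_t\phi-\dv_x\xi)(x,\sigma y)\,d\sigma,
\]
\[
B=B_0+\xi\otimes Y+Y\otimes\xi+\beta\,Y\otimes Y .
\]
Then $\xi+\frac1qy\cdot\p_y\xi=E$ and $\frac{q+1}q\beta+\frac1qy\cdot\p_y\beta=2\p_t\phi-\dv_x\xi$. Consequently
\[
\dv B=\dv_xB_0+E+2(\p_t\phi)Y=d\phi .
\]

Replacing $y$ by $\sigma y$ changes $t$ to a value in $[\sigma^2t,t]$. By the last bound in \eqref{E}, this increases $\phi t^{-1/2}$ and $\phi/t$ by a factor of at most $\sigma^{-C_\ell}$. It changes $\p_t\phi$ by at most $C_\ell(1-\sigma)\sigma^{-C_\ell}\phi/t$. As $q\to\infty$,
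\[
q\int_0^1\sigma^{q-1-C_\ell}d\sigma\to1,\qquad q\int_0^1(1-\sigma)\sigma^{q-1-C_\ell}d\sigma\to0 .
\]
So for large $m$, \eqref{E} gives
\[
|\xi|\le\frac{2\eta\phi}{\sqrt{mt}},\qquad|2\p_t\phi-\dv_x\xi|\le\frac{18\eta\phi}t,\qquad|\beta|\le\frac{19\eta\phi}t .
\]
Thus $B-B_0$ has operator norm at most $C\eta\phi/m$. Together with \eqref{B0} and $n\le6m$, this proves the two inequalities for $B$.

The size of $\phi$ is clear from its definition. Finally, for fixed $m$, \eqref{tame} and Lemma \ref{potentials}(ii) show that the quantities
\[
\phi,\qquad B_0,\qquad t^{1/2}E,\qquad t\dv_xE,\qquad t\p_t\phi
\]
and their images under $\n_x$ and $t\p_t$ are bounded by multiples of $\phi$. (Second derivatives of $u$ enter $\dv_xE$ only through $\Delta u=2\p_tf$.) Differentiating under the integral signs, we see that $|\n B|/\phi$ is bounded.
\end{proof}

From now on $M$ is fixed, and constants may depend on it. Let $Lh=\Delta h+2R_{ikjl}h^{kl}$ be the Lichnerowicz operator and $\mathcal Bh=\dv h-\frac12d\tr h$. On a Ricci-flat manifold one has \cite{Be}
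\begin{equation}\label{lin}
\frac d{ds}\Big|_{s=0}\Ric(g+sh)=-\tfrac12Lh+\tfrac12\mathcal L_{\mathcal Bh}\,g,\qquad\mathcal B(Lh)=\Delta(\mathcal Bh).
\end{equation}

\begin{lem}\label{solve}
Let $S$ be a smooth symmetric tensor on $M$ with $\mathcal BS=0$ and $|S|+|\n S|\le C\phi$. Then there is a smooth symmetric tensor $h$ with
\[
Lh=-2S,\qquad\mathcal Bh=0,\qquad|h|+|\n h|+|\n^2h|\le C\phi^{1/2}.
\]
\end{lem}

\begin{proof}
We first estimate the kernel $K_\tau$ of $e^{\tau L}$ on $N$. As $N$ is hyperk\"ahler, the trace-free symmetric tensors form three copies of $\Lambda^2_-$, and on each copy $-L$ is the Hodge Laplacian. So $-L\ge0$ on $L^2(N)$; compare \cite{DWW}. By finite propagation speed \cite{CGT}, the $L^2$ norm of $e^{\tau L}$ between two sets at distance $\delta$ is at most $e^{-\delta^2/4\tau}$. Since $N$ has bounded geometry, interior parabolic estimates in both variables give
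\[
|K_\tau(x,x')|\le Ce^{-\operatorname{dist}(x,x')^2/8\tau}\le C\tau^2H_{2\tau}(x,x')\qquad(\tau\ge1).
\]
The last step is the Cheeger--Yau bound $H_\tau\ge(4\pi\tau)^{-2}e^{-\operatorname{dist}^2/4\tau}$ \cite{CY}. For $\tau\le1$, Kato's inequality and the curvature bound give $|K_\tau|\le CH_\tau\le CH_{2\tau}$.

On $M$, the operator $L$ preserves the block decomposition of a symmetric tensor. On the diagonal block of a copy of $N$, it acts as $L$ in that factor and as the scalar Laplacian in the others. On all remaining blocks it is the rough Laplacian. So the factor $\tau^2$ is lost only once:
\begin{equation}\label{dom}
|e^{\tau L}S|\le C(1+\tau)^2P_{2\tau}|S| .
\end{equation}

Next we estimate $P_\tau\phi$. We may assume $q>32$, so that the Euclidean heat kernel gives $P_\tau(t^{-j})\le C(1+\tau)^{-j}$ for $j=8,16$. Since $\phi\le Ct^{-8}$, we have $P_\tau\phi\le C(1+\tau)^{-8}$.

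The function $\rho_i=(r(x_i)^2+t)^{1/2}$ is Lipschitz, so it is comparable to $\rho_i(z)$ on a ball of radius $c\rho_i(z)$ about any point $z$. Outside this ball we use the Cauchy--Schwarz inequality and the Gaussian bound. This gives
\[
P_\tau(\rho_i^{-16})\le C\rho_i^{-16}+C\big(P_\tau t^{-16}\big)^{1/2}e^{-c\rho_i^2/\tau}\le C\rho_i^{-16}.
\]
As $\phi$ is comparable to the geometric mean of the $\rho_i^{-16}$, H\"older's inequality gives $P_\tau\phi\le C\phi$. Combining the two bounds,
\begin{equation}\label{Pphi}
P_\tau\phi\le C(1+\tau)^{-4}\phi^{1/2}.
\end{equation}

By \eqref{dom} and \eqref{Pphi}, the integral $h=2\int_0^\infty e^{\tau L}S\,d\tau$ converges, $|h|\le C\phi^{1/2}$, and $Lh=-2S$. Since $\log\phi$ is Lipschitz, Schauder estimates on unit balls give the bounds on $\n h$ and $\n^2h$. By \eqref{lin}, $\Delta(\mathcal Bh)=0$. So $|\mathcal Bh|^2$ is bounded and subharmonic, and
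\[
|\mathcal Bh|^2\le P_\tau|\mathcal Bh|^2\le CP_\tau\phi\to0\qquad\text{as }\tau\to\infty. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{example} and Corollary \ref{threshold}]
For large $n$ take $m=\lfloor n/5\rfloor$ and $q=n-4m$. Define $S$ by \eqref{S}, with $\phi$ and $B$ from Proposition \ref{linear}. Then $\mathcal BS=0$, and there is an absolute constant $C_0$ such that
\[
S\ge\frac{2-C_0\eta}{n-2}\,\phi\,g,\qquad\tr S=\frac{2n\phi-2\tr B}{n-2}\le\frac{2n+C_0\eta}{n-2}\,\phi .
\]
Let $h$ be given by Lemma \ref{solve}. It is bounded, so $g_s=g+sh$ is a complete metric on the noncompact manifold $M$ for small $s>0$. The nonlinear terms in $\Ric(g_s)$ are bounded by $Cs^2(|h|+|\n h|+|\n^2h|)^2\le Cs^2\phi$. By \eqref{lin}, uniformly on $M$,
\[
\Ric(g_s)=sS+O(s^2\phi),\qquad R(g_s)=s\tr S+O(s^2\phi).
\]
Hence, for small $s$,
\[
\Ric(g_s)\ge\frac{1-C_0\eta}n\,R(g_s)\,g_s>0 .
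\]
If $C_0\eta<1/4$, then $\frac{1-C_0\eta}n>\frac1{2(n-1)}$, and so $A_{g_s}>0$. Since $\eta$ is arbitrarily small, this proves Theorem \ref{example}. It also gives $\liminf n\e_n\ge1$, and Proposition \ref{einstein} completes the proof of Corollary \ref{threshold}.
\end{proof}

\end{document}
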